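# The ground state of a large trapped Fermi system at the scale of the level spacing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study trapped fermions in dimension $d\ge2$ in the joint mean-field and semi-classical scaling $N=\hbar^{-d}$, with a smooth interaction of positive type. We prove that the reduced density matrix of the exact ground state lies within $O(\log^2N)$ of the Hartree minimizer in trace norm, provided the Hartree levels do not cluster at the Fermi energy. At weak coupling this proviso holds for every trap and most chemical potentials. For most small perturbations of the trap, we also establish Landau's quasi-particle picture down to the level spacing $1/N$. At any coupling, the spectral function has sharp peaks. At weak coupling, the ground state is unique and close in norm to a Slater determinant, and the many-body levels follow those of free quasi-particles, uniformly in $N$.

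## 1. Introduction

### 1.1. Introduction

Consider $n$ spinless fermions in $\mathbb R^d$, $d\ge2$, with Hamiltonian
$$
{\rm H}_n=\sum_{i=1}^n\big(-\hbar^2\Delta_{x_i}+U(x_i)\big)+\frac\lambda N\sum_{i<j}V(x_i-x_j),\qquad N\equiv\hbar^{-d},
$$
where $0<\hbar\le\frac12$ and $0<\lambda\le1$. We do not assume that $V$ is small, so $\lambda=1$ means arbitrary coupling. We mostly fix a chemical potential $\mu$ and work on Fock space with
$$
\mathcal H=\bigoplus_{n\ge0}\Big({\rm H}_n-\mu n+\frac{\lambda V(0)}{2N}\,n\Big).
$$
The last term is a convenient shift of $\mu$. We write $\gamma_\Psi$ for the one-particle reduced density matrix of a state $\Psi$, and $\varrho_\Psi(x)=N^{-1}\gamma_\Psi(x,x)$.

The convergence of ground states to Thomas–Fermi theory goes back to Lieb and Simon [LS] for densities and to Fournais, Lewin and Solovej [FLS] for Wigner functions; see also [C1]. Cárdenas [C2] obtained the first rate. In $d=3$, his trace-norm error is $N\hbar^{1/2}$ for regular interactions, up to a logarithm, and he covers Coulomb interactions with a smaller exponent. The proof passes through the Hartree minimizer, whose distance to the Thomas–Fermi state is a one-body problem treated in [CL]. This leaves the many-body question: **how close is the true ground state to mean-field theory?**

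For trapped bosons, the number of excitations stays bounded and the low-lying spectrum is known [GS, LNSS]. For fermions, Landau's theory [L] predicts an analogue: the low-lying states correspond to those of a free Fermi sea. In a finite system, individual quasi-particle levels should be resolved; see [AGKL].

On the torus, bosonization gives the correlation energy [BNPSS, BPSS, CHN] and the occupation numbers of trial states [BL, BLN, OY]. As explained in [BLN], these energy asymptotics are too coarse to transfer the latter results to the ground state. We know of no published result that bounds the number of excitations in the ground state by less than a power of $N$. Here we obtain logarithmic bounds in general traps, and bounds of order one in typical traps.

### 1.2. The level spacing and Hartree theory

Let $\gamma^{\rm H}$ minimize the convex Hartree functional
$$
\mathscr E(\gamma)={\rm Tr}(-\hbar^2\Delta+U-\mu)\gamma+\frac{\lambda N}2\iint\varrho_\gamma(x)V(x-y)\varrho_\gamma(y)\,dx\,dy
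$$
over $0\le\gamma\le1$; see [Ng]. The Hartree operator
$$
h^{\rm H}=-\hbar^2\Delta+U+\lambda V*\varrho_{\gamma^{\rm H}}-\mu
$$
does not depend on the minimizer, and $\mathbb 1(h^{\rm H}<0)\le\gamma^{\rm H}\le\mathbb 1(h^{\rm H}\le0)$.

The mean spacing of its eigenvalues is of order $1/N$. To measure clustering, let $\kappa\ge1$ and $M\ge0$. We call a one-body operator $h$ **$(\kappa,M)$-regular** if
$$
\nu(\Omega)\equiv{\rm Tr}\,\mathbb 1(|h|\le\Omega)\le\kappa N\Omega+M\qquad\text{for all }0\le\Omega\le1 .
$$
For $M=0$, this implies a gap of at least $1/(\kappa N)$ on each side of the Fermi energy.

The difficulty is that the correlation energy is expected to be of order $\hbar$, which amounts to $N^{1-1/d}$ level spacings. The interaction is therefore not small compared with the gap, even for small $\lambda$. In particular, stability theorems for gapped lattice fermions [DS, H] do not apply. We avoid computing the correlation energy altogether.

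*Organization of this article.* Section 2 states the results and Section 3 collects preliminaries. Sections 4 and 5 contain the operator and number estimates. Section 6 treats a fixed trap, and Section 7 treats typical chemical potentials and traps.

## 2. Main results

### 2.1. Statements

**Condition 1.** The trap $U$ is continuous and tends to $+\infty$ at infinity. The interaction $V$ is a real, even Schwartz function with $\widehat V\ge0$. The chemical potential lies in a fixed compact interval $I$ of positive length.

This condition is assumed throughout. Let $h$ be a one-body operator with orthonormal eigenbasis $(u_j)$ and eigenvalues $(e_j)$. Put $P=\mathbb 1(h<0)$. Set $c_j=a^*(u_j)$ if $u_j\in{\rm Ran}\,P$, and $c_j=a(u_j)$ otherwise. The number of excitations and the free excitation energy are
$$
\mathcal N=\sum_jc_j^*c_j,\qquad\mathbb H_0=\sum_j|e_j|\,c_j^*c_j .
$$

**Theorem 1 (Convergence of states).** *Suppose that $h=h^{\rm H}$ is $(\kappa,M)$-regular. Then every ground state $\Psi$ of $\mathcal H$ satisfies*
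$$
\langle\mathcal N\rangle_\Psi\le C_\kappa(M+\log N),\qquad
\|\gamma_\Psi-\gamma^{\rm H}\|_{\rm Tr}\le C_\kappa(M+\log N)\log N .\tag{2.1}
$$
*If $n={\rm Tr}\,\gamma^{\rm H}$ is an integer and $\lambda\kappa\le c$, then (2.1) also holds for every ground state of ${\rm H}_n$. At any coupling, a state $\psi$ with $\langle\mathcal H\rangle_\psi\le\inf{\rm spec}\,\mathcal H+\omega$, where $0\le\omega\le N$, satisfies*
$$
\langle\mathcal N\rangle_\psi\le C_\kappa\big(\sqrt{N\omega}+M+\log N\big).
$$

**Theorem 2 (Most chemical potentials are regular).** *For every $\varepsilon>0$ there are $\kappa,\lambda_0>0$ with the following property. For all $\lambda\le\lambda_0$ and all $\hbar$, the operator $h^{\rm H}$ is $(\kappa,0)$-regular for $\mu\in I$ outside a set of measure at most $\varepsilon$. For these $\mu$, the minimizer $\gamma^{\rm H}$ is a projection of some rank $n$, and every ground state $\Psi$ of ${\rm H}_n$ satisfies*
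$$
\|\gamma_\Psi-\gamma^{\rm H}\|_{\rm Tr}\le C_\varepsilon\log^2N .
$$

The logarithms disappear in typical traps. Write $V(x-y)=\sum_{\alpha\ge1}\varphi_\alpha(x)\varphi_\alpha(y)$ as in Lemma 3.1 below. For $0<\tau\le1$, let
$$
U_\xi=U+\tau\sum_\alpha\alpha^{-1}\xi_\alpha\varphi_\alpha ,
$$
where the $\xi_\alpha$ are independent and uniform on $[-1,1]$. Then $\|U_\xi-U\|_\infty\le C\tau$. For a ground state $\Psi$ in the trap $U_\xi$, set
$$
h_\Psi=-\hbar^2\Delta+U_\xi+\lambda V*\varrho_\Psi-\mu .
$$

If $\Psi$ has energy $E$, the *spectral function* of the orbital $u_j$ is the probability measure $\mathfrak m_j$ defined by
$$
\int g\,d\mathfrak m_j=\langle a^*(u_j)\Psi,g(\mathcal H-E)a^*(u_j)\Psi\rangle+\langle a(u_j)\Psi,g(E-\mathcal H)a(u_j)\Psi\rangle .
$$
Without interaction it is the point mass at $e_j$.

**Theorem 3 (Quasi-particles at any coupling).** *For every ground state of $\mathcal H$, the bound*
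$$
\int\frac{(s-e_j)^2}{|s|+\eta}\,d\mathfrak m_j(s)\le\frac{C'}N\qquad\text{for all }j\text{ with }e_j\le1\tag{2.2}
$$
*holds in each of the following cases.*

*(a) The operator $h=h^{\rm H}$ is $(\kappa,M)$-regular, $\eta=(M+\log N)^2/N$, and $C'=C_\kappa$.*

*(b) The trap is $U_\xi$, $h=h_\Psi$, $\eta=1/N$, and $C'=C_{\tau,\varepsilon}$. For any given $\lambda,\mu,\hbar$ and $\varepsilon>0$, this holds with probability at least $1-\varepsilon$.*

**Theorem 4 (Adiabatic continuity).** *For every $\varepsilon\in(0,1)$ there is $\lambda_0>0$ with the following property. Let $\lambda\le\lambda_0$, $\tau\in(0,1]$ and $\hbar\le\hbar_0(\tau)$. Take the trap $U_\xi$, and choose $\mu$ uniformly in $I$, independently of $\xi$. Then, with probability at least $1-\varepsilon$, the ground state $\Psi$ of $\mathcal H$ is unique and the following hold for $h=h_\Psi$.*

*(i) The Slater determinant $\Phi$ with density matrix $P$ satisfies*
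$$
1-|\langle\Phi,\Psi\rangle|^2\le\langle\mathcal N\rangle_\Psi\le\varepsilon .
$$

*(ii) Let $0=E_0<E_1\le\cdots$ be the eigenvalues of $\mathcal H-\inf{\rm spec}\,\mathcal H$, and let $0=E_0^0<E_1^0\le\cdots$ be those of $\mathbb H_0$. Then $E_1\ge c_\varepsilon/N$. Moreover, with $k'=\lfloor(1+\varepsilon)k\rfloor$,*
$$
(1-\varepsilon)E_k^0\le E_k\le(1+\varepsilon)E^0_{k'}\qquad\text{whenever }E^0_{k'}\le1 .
$$

**Remark 2.1.** By (2.2), the mass of $\mathfrak m_j$ at distance at least $\Gamma$ from $e_j$ is at most $C'(|e_j|+\eta+\Gamma)/(N\Gamma^2)$. Consider case (b), which needs no hypothesis on the one-body spectrum. A level with $|e_j|\gg1/N$ produces a peak of almost full weight and of width $O(\sqrt{|e_j|/N})\ll|e_j|$. A level with $|e_j|=O(1/N)$ lies within $O(1/N)$ of an exact addition or removal energy. The latter statement is Koopmans' approximation at the scale of the level spacing.

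**Remark 2.2.** The hypothesis $M=0$ is not vacuous at strong coupling. For a fixed confining $U_0$, the maximal inequality shows that $h=-\hbar^2\Delta+U_0-\mu$ is $(\kappa,0)$-regular for $\mu$ outside a set of measure $C/\kappa$. This $h$ is the Hartree operator of the trap $U_0-\lambda V*\varrho_P$, a uniformly bounded perturbation of $U_0$.

**Remark 2.3.** Our results have several limitations. Unlike [C2], we do not cover singular interactions. We do not improve the one-body comparison between Hartree and Thomas–Fermi theory. The exceptional sets depend on $\hbar$ and are small in $\mu$, not necessarily in $n$; the good values select closed shells. The random phase approximation suggests that order one is the true size of $\langle\mathcal N\rangle_\Psi$ (see [OY]), but we prove no lower bound.

### 2.2. Outline of the proof

(i) We write the interaction as a sum of squares of density fluctuations $Y_\alpha$. Minimizing over the background density gives an operator $K\ge0$ with $\langle Y_\alpha\rangle^2\le2\langle K\rangle$ in every state. This is a form of Gaussian domination [DLS], obtained here without reflection positivity. Optimizing a mean field in this way is reminiscent of the approximating Hamiltonian method [B].

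(ii) We combine this inequality with a pull-through formula, a tool from quantum field theory [BFS]. A bootstrap shows that creation and annihilation operators shift the spectrum of $K$ almost as in the free gas, down to energies of order $\lambda/N$. This is the main new estimate. Different bootstraps for occupation numbers of trial states appear in [BL, BLN, OY].

(iii) We sum over energy shells. As in [C2], the levels closest to the Fermi energy are simply counted. The statements about typical parameters follow from concavity and averaging, in the spirit of [W, AW].

### 2.3. Notations

States are normalized. Constants $C,c$ depend only on $d,U,V,I$ and on any indicated subscripts. They remain uniform when a potential of bounded size is added to $U$. We put $\delta=\lambda/N$, and $|z|$ denotes the norm of the real space $\ell^2$.

## 3. Preliminaries

### 3.1. Second quantization

**Lemma 3.1.** *There are real functions $\varphi_\alpha$ such that*
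$$
V(x-y)=\sum_\alpha\varphi_\alpha(x)\varphi_\alpha(y),\qquad\sum_\alpha|\nabla\varphi_\alpha|^2\le C,\qquad\|e^{-|x|}\varphi_\alpha\|_\infty\le C\alpha^{-5}.
$$

*Proof.* Write $V=w*w$ with $w$ real, even and in every $H^s$. For any real orthonormal basis $(g_\alpha)$ of $L^2$, Parseval's identity gives the first two claims for $\varphi_\alpha=w*g_\alpha$.

Let $Tg=(-\Delta+|x|^2)^de^{-\langle x\rangle}(w*g)$. This operator stays bounded when multiplied on the left by any power of $-\Delta+|x|^2$. Hence its singular values decay faster than any power. Choose the $g_\alpha$ as eigenvectors of $T^*T$ in decreasing order of the eigenvalues, discarding the kernel, on which $w*g=0$. Sobolev's inequality gives the last claim. ∎

Set $f_\alpha=\sqrt\delta\,\varphi_\alpha$, $X_\alpha=d\Gamma(f_\alpha)$ and $X(\psi)=(\langle X_\alpha\rangle_\psi)_\alpha$. Then
$$
\sum_\alpha f_\alpha^2=V(0)\delta,\qquad
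\|z\cdot f\|_\infty\le C\sqrt\delta\,|z|,\quad\text{where }z\cdot f=\sum_\alpha z_\alpha f_\alpha .\tag{3.1}
$$
Let $h(z,\mu)=-\hbar^2\Delta+U-\mu+z\cdot f$. For every $y\in\ell^2$, with $Y_\alpha=X_\alpha-y_\alpha$,
$$
\mathcal H=d\Gamma(h(y,\mu))+\tfrac12\sum_\alpha Y_\alpha^2-\tfrac12|y|^2 .\tag{3.2}
$$
The sum $\sum_\alpha Y_\alpha^2$ is bounded on each $n$-particle sector.

### 3.2. Properties of the Hartree states

We call $h$ *admissible* if it is obtained from $-\hbar^2\Delta+U+W-\mu$, with $\|W\|_\infty\le C$, by keeping the eigenfunctions and moving each eigenvalue by at most $C$. Vectors in ${\rm Ran}\,\mathbb 1(h\le1)$ are called *low*.

**Lemma 3.2.** *Every admissible $h$ satisfies*
$$
h\ge-C,\qquad{\rm Tr}\,\mathbb 1(h\le2)\le CN,\qquad\|f_\alpha\mathbb 1(h\le1)\|\le C\sqrt\delta\,\alpha^{-5}.
$$

*Proof.* It suffices to treat the Schrödinger operator and the projections $\mathbb 1(h\le E)$ for fixed $E$. The counting bound follows by Neumann bracketing.

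Choose a ball $B$ and a constant $A$ with $U+W-\mu+A\mathbb 1_B\ge E+2$, and put $h^\sharp=h+A\mathbb 1_B$. For $u\in{\rm Ran}\,\mathbb 1(h\le E)$, Duhamel's formula gives
$$
u=A\int_0^\infty e^{-th^\sharp}\mathbb 1_Be^{th}u\,dt .
$$
Since $\|e^{|x|}e^{-th^\sharp}e^{-|x|}\|\le e^{-t(E+1)}$, we obtain $\|e^{|x|}u\|\le C\|u\|$. Now apply Lemma 3.1. ∎

In particular, we may always assume $M\le CN$.

Let $y^{\rm H}_\alpha={\rm Tr}f_\alpha\gamma^{\rm H}$, so that $h^{\rm H}=h(y^{\rm H},\mu)$. The inequality $\mathscr E(\gamma^{\rm H})\le0$ gives $\frac12|y^{\rm H}|^2\le{\rm Tr}\,h(0,\mu)_-\le CN$. By (3.1), $h^{\rm H}$ is admissible.

From now on, $P$ may also contain some of the zero modes of $h$. This changes neither $\mathbb H_0=d\Gamma(h)+{\rm Tr}\,h_-$ nor the estimates below. It changes $\mathcal N$, and $P$ in trace norm, by at most $\nu(0)\le M$. We write $Q=1-P$.

### 3.3. Gaussian domination

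For admissible $h$, define
$$
F(h)=\inf_\psi\mathcal F(\psi),\qquad
\mathcal F(\psi)=\langle\mathbb H_0\rangle_\psi+\tfrac12\sum_\alpha\big(\langle X_\alpha^2\rangle_\psi-\langle X_\alpha\rangle_\psi^2\big).
$$
The variance is concave in the state, so it suffices to minimize over states of definite particle number. On each sector the variance term is norm continuous, and $\mathbb H_0$ has compact resolvent on Fock space. Hence a minimizer with definite particle number exists. Testing with the Slater determinant of $P$ gives
$$
0\le F(h)\le\tfrac12\sum_\alpha\|Qf_\alpha P\|_{\rm HS}^2\le C\lambda .\tag{3.3}
$$

For $y\in\ell^2$, put
$$
K_y=\mathbb H_0+\tfrac12\sum_\alpha Y_\alpha^2-F(h).
$$
Then every state satisfies
$$
\langle K_y\rangle_\psi=\mathcal F(\psi)-F(h)+\tfrac12|X(\psi)-y|^2\ \ge\ \tfrac12|X(\psi)-y|^2 .\tag{3.4}
$$
In particular, $K_y\ge0$. A minimizer $\Psi_*$ of $\mathcal F$ satisfies $K_y\Psi_*=0$ for $y=X(\Psi_*)$. By (3.3) and (3.4), $K=K_y$ obeys
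$$
K\ge0,\qquad\sum_\alpha Y_\alpha^2\le C(K+1),\qquad
\pm Y_\alpha\le C\alpha^3\,\frac{K+\Omega}{\sqrt\Omega}\quad\text{for all }\Omega>0 .\tag{3.5}
$$
The factor $\alpha^3$ is superfluous here, but it allows us to treat Theorem 3(b) at the same time.

## 4. Operator estimates

In this section, $h$ is admissible and $K=d\Gamma(h)+\frac12\sum_\alpha Y_\alpha^2+{\rm const}$ satisfies (3.5). No regularity of the spectrum of $h$ is assumed. The projections $\Pi_\omega=\mathbb 1(K\le\omega)$ have finite rank, and we put $\overline\Pi_\omega=1-\Pi_\omega$. By (3.5),
$$
\|(K+\Omega)^{-1/2}Y_\alpha\Pi_\Omega\|\le C\alpha^3 .\tag{4.1}
$$

Write $A_+=a^*$ and $A_-=a$. For $\sigma=\pm$ we have $[Y_\alpha,A_\sigma(u)]=\sigma A_\sigma(f_\alpha u)$. This gives the pull-through formula
$$
[K,A_\sigma(u)]=\sigma A_\sigma(hu)+\sigma R_\sigma(u),\qquad
R_\sigma(u)=\tfrac12\sum_\alpha\{Y_\alpha,A_\sigma(f_\alpha u)\}.\tag{4.2}
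$$
Note that $R_\sigma(u)^*=R_{-\sigma}(u)$. Moving $Y_\alpha$ to the right, and using Cauchy–Schwarz with (3.1) and (3.5), we obtain the crude bound
$$
\|R_\sigma(u)\Pi_\omega\|\le C\sqrt{\delta(1+\omega)}\,\|u\| .\tag{4.3}
$$

To improve it for low vectors, define
$$
r(\Omega,\zeta)=\sup\big\{\|\Pi_\Omega R_\sigma(u)\zeta\|:\ \sigma=\pm,\ u\text{ low},\ \|u\|\le1\big\}.
$$
Given $\omega>0$, let $\Omega_m=2^m\omega$ for $m\ge0$. The spectral theorem gives
$$
c\,\|(K+\omega)^{-1/2}\chi\|^2\le\sum_m\Omega_m^{-1}\|\Pi_{\Omega_m}\chi\|^2\le C\,\|(K+\omega)^{-1/2}\chi\|^2 .\tag{4.4}
$$

**Proposition 4.1.** *There is $\omega_0=C_0\delta$, with $C_0\ge1$, such that the following hold for all $\omega\ge\omega_0$ and all $\zeta\in{\rm Ran}\,\Pi_\omega$ with $\|\zeta\|\le1$.*

*(a) If $u\in{\rm Ran}\,\mathbb 1(\sigma h\le\omega)$, then $\|(K+\omega)^{1/2}A_\sigma(u)\zeta\|\le C\sqrt\omega\,\|u\|$.*

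*(b) For every $v$, $\|(K+\omega)^{-1/2}\{Y_\alpha,A_\sigma(v)\}\zeta\|\le C\alpha^3\|v\|$.*

*(c) We have $\sum_m\Omega_m^{-1}r(\Omega_m,\zeta)^2\le C\delta$. In particular, $\|(K+\omega)^{-1/2}R_\sigma(u)\zeta\|\le C\sqrt\delta\,\|u\|$ for low $u$.*

*Proof.* We choose $C_0$ at the end; the other constants in the proof do not depend on it until then. Let $\beta$ be the smallest number such that, for all $\omega\ge\omega_0$ and both signs,
$$
\|K^{1/2}\overline\Pi_{4\omega}A_\sigma(u)\Pi_\omega\|\le\beta\|u\|\qquad\text{if }u\in{\rm Ran}\,\mathbb 1(\sigma h\le\omega),\tag{4.5}
$$
$$
\sqrt\omega\,\|\Pi_{4\omega}A_\sigma(u)\Pi_\omega\|\le\beta\|u\|\qquad\text{if }u\in{\rm Ran}\,\mathbb 1(\sigma h\le-2\omega).\tag{4.6}
$$
Together these imply
$$
\|(K+\omega)^{1/2}A_\sigma(u)\Pi_\omega\|\le C\beta\|u\|\qquad\text{if }u\in{\rm Ran}\,\mathbb 1(\sigma h\le-2\omega).\tag{4.7}
$$
We shall show that $\beta\le C\sqrt\delta$. By density, we may take $u$ to be a normalized finite combination of eigenfunctions.

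*Step 1: an integral formula.* Put $u_t=e^{t\sigma h}u$. Let $\Theta=\overline\Pi_{4\omega}$ in the case (4.5), and $\Theta=\Pi_{4\omega}$ in the case (4.6). In both cases $\Theta e^{-tK}A_\sigma(u_t)e^{tK}\zeta\to0$ as $t\to\infty$. Differentiating this expression with (4.2), we find
$$
\Theta A_\sigma(u)\zeta=\sigma\int_0^\infty\Theta e^{-tK}R_\sigma(u_t)e^{tK}\zeta\,dt .\tag{4.8}
$$

We have $\|e^{tK}\zeta\|\le e^{\omega t}$ and $\|K^{1/2}\overline\Pi_{4\omega}e^{-tK}\|\le Ct^{-1/2}e^{-3\omega t}$. Inserting (4.3) into (4.8) bounds the left sides of (4.5) and (4.6) by $C\sqrt{\delta(1+\omega)/\omega}$. Thus $\beta<\infty$, and the bound is $C\sqrt\delta$ when $\omega\ge\frac14$.

If $\omega<\frac14$ and $u\in{\rm Ran}\,\mathbb 1(h>1)$, then $\sigma=-$ and $\|u_t\|\le e^{-t}$. The same computation again gives $C\sqrt\delta$. It remains to treat low $u$.

*Step 2: ordering the factors.* Let $\Omega\ge\omega\ge\omega_0$, and let $T=\frac12\{Y_\alpha,A_\sigma(v)\}$ with $\|v\|\le1$. Split $v=v_0+v_++v_-$ according to
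$$
|h|\le2\Omega,\qquad\sigma h>2\Omega,\qquad\sigma h<-2\Omega .
$$
Up to commutators of norm at most $C\sqrt\delta$, the operator $T$ equals
$$
A_\sigma(v_0)Y_\alpha+A_\sigma(v_+)Y_\alpha+Y_\alpha A_\sigma(v_-).
$$
We use (4.1) in each term. For the first, we also use (4.5) at the level $2\Omega$:
$$
\begin{aligned}
\|\Pi_\Omega A_\sigma(v_0)Y_\alpha\zeta\|
&\le\|\Pi_{8\Omega}Y_\alpha\zeta\|+\|K^{1/2}\overline\Pi_{8\Omega}A_{-\sigma}(v_0)\Pi_\Omega\|\,\|K^{-1/2}\overline\Pi_{8\Omega}Y_\alpha\zeta\|\\
&\le\|\Pi_{8\Omega}Y_\alpha\zeta\|+C\alpha^3\beta .
\end{aligned}
$$
For the other two, we use (4.7) at the level $\Omega$:
$$
\|\Pi_\Omega A_\sigma(v_+)Y_\alpha\zeta\|\le\|(K+\Omega)^{1/2}A_{-\sigma}(v_+)\Pi_\Omega\|\,\|(K+\Omega)^{-1/2}Y_\alpha\zeta\|\le C\alpha^3\beta,
$$
$$
\|\Pi_\Omega Y_\alpha A_\sigma(v_-)\zeta\|\le\|\Pi_\Omega Y_\alpha(K+\Omega)^{-1/2}\|\,\|(K+\Omega)^{1/2}A_\sigma(v_-)\zeta\|\le C\alpha^3\beta .
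$$
Hence
$$
\|\Pi_\Omega T\zeta\|\le\|\Pi_{8\Omega}Y_\alpha\zeta\|+C\alpha^3(\beta+\sqrt\delta).
$$

The right side does not depend on $v$ or $\sigma$. Put $\beta'=1+(\beta+\sqrt\delta)/\sqrt{\omega_0}$. By (4.4) and (4.1),
$$
\Big(\sum_m\Omega_m^{-1}\sup_{v,\sigma}\|\Pi_{\Omega_m}T\zeta\|^2\Big)^{1/2}\le C\alpha^3\beta' .\tag{4.9}
$$
For normalized low $u$, Lemma 3.2 gives $\|f_\alpha u\|\le C\sqrt\delta\,\alpha^{-5}$. Summing over $\alpha$ with Minkowski's inequality, we obtain
$$
\Big(\sum_m\Omega_m^{-1}r(\Omega_m,\zeta)^2\Big)^{1/2}\le C\sqrt\delta\,\beta' .\tag{4.10}
$$

*Step 3: closing the bootstrap.* Let $u$ be low; then so is $u_t$. In the case (4.6), the estimate (4.10) gives
$$
r(4\omega,e^{tK}\zeta)\le C\sqrt{\omega\delta}\,\beta'e^{\omega t}.
$$
Since $\|u_t\|\le e^{-2\omega t}$, formula (4.8) bounds the left side of (4.6) by $C\sqrt\delta\,\beta'$.

In the case (4.5), apply $\Delta_m=\Pi_{\Omega_m}-\Pi_{\Omega_{m-1}}$, $m\ge3$, to (4.8). We have $\|\Delta_me^{-tK}\|\,\|u_t\|\le e^{-3t\Omega_m/8}$. Expand $e^{tK}\zeta$ in its power series, and put $\zeta_k=(K/\omega)^k\zeta$, so that $\|\zeta_k\|\le1$. Integrating term by term and using $\Omega_m\ge8\omega$, we get
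$$
\|\Delta_mA_\sigma(u)\zeta\|\le\frac8{3\Omega_m}\sum_{k\ge0}3^{-k}\,r(\Omega_m,\zeta_k).
$$
Multiply by $\Omega_m^{1/2}$, take the $\ell^2$ norm in $m$, and apply (4.10) to each $\zeta_k$. This bounds the left side of (4.5) by $C\sqrt\delta\,\beta'$.

We have proved
$$
\beta\le C\sqrt\delta+CC_0^{-1/2}(\beta+\sqrt\delta).
$$
Since $\beta$ is finite, a large $C_0$ gives $\beta\le C\sqrt\delta$ and $\beta'\le C$. Claims (a), (b) and (c) now follow from (4.5), (4.9) and (4.10), together with (4.4). ∎

## 5. Number estimates

In this section, $h$ is admissible and $(\kappa,M)$-regular, and $K=K_y$ for some $y\in\ell^2$.

**Lemma 5.1.** *If $K\Psi=0$, then $\langle\mathcal N\rangle_\Psi\le C(\lambda\kappa+M)$.*

*Proof.* The modes with $|e_j|>1$ contribute at most $\langle\mathbb H_0\rangle_\Psi\le F(h)\le C\lambda$. Those with $|e_j|\le\min(\omega_0,1)$ contribute at most $\kappa N\omega_0+M$.

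For the remaining modes, $c_j=A_\sigma(u_j)$ with $\sigma e_j=-|e_j|$. Thus (4.2) reads
$$
(K+|e_j|)\,c_j\Psi=\sigma R_\sigma(u_j)\Psi .
$$
With $\Omega_m=2^m\omega_0$, the spectral theorem gives
$$
\|c_j\Psi\|^2\le C\sum_{m:\ \Omega_m\ge|e_j|}\Omega_m^{-2}\,r(\Omega_m,\Psi)^2 .
$$
Sum over $j$ and use Proposition 4.1(c). The result is at most
$$
C\sum_m\frac{\nu(\min(\Omega_m,1))}{\Omega_m}\cdot\frac{r(\Omega_m,\Psi)^2}{\Omega_m}
\le C\delta\Big(\kappa N+\frac M{\omega_0}\Big)\le C(\lambda\kappa+M).\qquad∎
$$

Applying this lemma to a modified one-body operator gives an inequality valid in all states.

**Lemma 5.2.** *For $0<\epsilon\le\frac12$ and $0<L\le1$,*
$$
K\ \ge\ \mathbb D-CL\Big(\frac{\lambda\kappa}\epsilon+M\Big),\qquad
\mathbb D=\sum_j\min\big((1-\epsilon)|e_j|,L\big)\,c_j^*c_j .
$$

*Proof.* Define $h'$ by moving each $e_j$ towards zero by $\min((1-\epsilon)|e_j|,L)$, keeping $P$. Then $h'$ is admissible, and its free excitation energy is $\mathbb H_0-\mathbb D$. Since $|e_j'|\ge\max(\epsilon|e_j|,|e_j|-1)$, Lemma 3.2 shows that $h'$ is $(C\kappa/\epsilon,M)$-regular.

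By (3.4), $K\ge\mathbb D+F(h')-F(h)$. Let $\Psi'$ be a minimizer for $F(h')$. Using it as a trial state for $F(h)$ gives
$$
F(h)-F(h')\le\langle\mathbb D\rangle_{\Psi'}\le L\langle\mathcal N\rangle_{\Psi'} .
$$
Now apply Lemma 5.1 to $h'$. ∎

**Lemma 5.3.** *Let $\zeta$ be a normalized eigenvector of $K$ with eigenvalue at most $\omega$, where $\omega\ge1/N$. Then*
$$
\|\gamma_\zeta-P\|_{\rm Tr}\le C_\kappa\big(\langle\mathcal N\rangle_\zeta+M+\sqrt{N\omega}\,\log N\big).
$$

*Proof.* Increasing $\omega$ by a constant factor, we may assume $\omega\ge\omega_0$. Put $\theta=\sqrt{\omega/N}$. The two diagonal blocks of $\gamma_\zeta-P$ have total trace norm $\langle\mathcal N\rangle_\zeta$. It therefore suffices to bound $\sum_j\|Q\gamma_\zeta u_j\|$, where the sum runs over $u_j\in{\rm Ran}\,P$.

Fix such a $u=u_j$, and a normalized $v\in{\rm Ran}\,Q\cap D(h)$. Since $\langle[K,a^*(u)a(v)]\rangle_\zeta=0$, formula (4.2) gives
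$$
\langle(h-e_j)v,\gamma_\zeta u\rangle
=\langle R_-(u)\zeta,a(v)\zeta\rangle+\langle R_+(v)\zeta,a^*(u)\zeta\rangle-\langle\{a^*(u),R_-(v)\}\rangle_\zeta .
$$
The first term is at most $C\sqrt{\delta\omega}\le C\theta$ in modulus, by Proposition 4.1(a) and (c). The same holds for the second term if $v$ is low. For general $v$, (4.3) bounds the second term by $C(\theta+\sqrt\delta\,\|c_j\zeta\|)$.

For the third term, the anticommutation relations give
$$
\{a^*(u),R_-(v)\}=\sum_\alpha\Big(\langle v,f_\alpha u\rangle Y_\alpha+a(f_\alpha v)a^*(f_\alpha u)-\tfrac12\langle v,f_\alpha^2u\rangle\Big).
$$
By (3.4), $|\langle Y_\alpha\rangle_\zeta|\le\sqrt{2\omega}$. Together with Lemma 3.2, this bounds the expectation by $C\theta$.

On ${\rm Ran}\,Q$ we have $h-e_j\ge|e_j|$, and on ${\rm Ran}\,\mathbb 1(h>1)$ we have $h-e_j\ge1$. Treating the low subspace and its complement separately, we conclude that
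$$
\|Q\gamma_\zeta u_j\|\le C\min\Big(1,\frac\theta{|e_j|}\Big)+C\theta+C\sqrt\delta\,\|c_j\zeta\| .
$$
There are at most $CN$ values of $j$. A dyadic decomposition in $|e_j|$, with $\theta\ge1/N$, bounds the sum of the first two terms by $C_\kappa(M+N\theta\log N)$. By Cauchy–Schwarz, the last terms sum to at most $C\langle\mathcal N\rangle_\zeta^{1/2}\le C(1+\langle\mathcal N\rangle_\zeta)$. ∎

## 6. Proof of Theorems 1 and 3(a)

In this section constants may depend on $\kappa$. Let $h=h^{\rm H}$, $y=y^{\rm H}$, $K=K_y$ and $\eta=(M+\log N)^2/N$. By (3.2), $\mathcal H$ and $K$ differ by a constant.

*Proof of Theorem 1.* Let $\Psi_*$ minimize $\mathcal F$. Lemmas 5.1 and 5.3, applied to $K_{X(\Psi_*)}$, give
$$
\|\gamma_{\Psi_*}-P\|_{\rm Tr}\le C(M+\log N).
$$
Also $\|P-\gamma^{\rm H}\|_{\rm Tr}\le M$. By (3.1) and (3.4),
$$
\inf{\rm spec}\,K\le\tfrac12|X(\Psi_*)-y|^2\le C\delta\,\|\gamma_{\Psi_*}-\gamma^{\rm H}\|_{\rm Tr}^2\le C\eta .\tag{6.1}
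$$

Lemma 5.2 with $\epsilon=\frac12$ gives, for $0<L\le\frac12$,
$$
\mathcal N\le\nu(2L)+L^{-1}\mathbb D\le L^{-1}K+C(NL+M+1).
$$
For a state $\psi$ with excess energy $\omega\le N$, we have $\langle K\rangle_\psi\le\omega+C\eta\le CN$. Choosing $L=\min\big(\sqrt{(\omega+\eta)/N},\frac12\big)$ proves the asserted bound on $\langle\mathcal N\rangle_\psi$. Combining this with Lemma 5.3 proves (2.1) for every eigenvector of $K$ with eigenvalue at most $C\eta$. In particular, it holds for the ground states of $\mathcal H$.

For the assertion about ${\rm H}_n$, it therefore suffices to find an $n$-particle state with $\langle K\rangle\le C\eta$. Assign the zero modes so that ${\rm Tr}\,P=n$. Put
$$
h'=h+L(1-2P),\qquad L=(M+1)/N .
$$
This operator is admissible and $(\kappa+1,0)$-regular. Let $\Psi'$ be a minimizer for $F(h')$ with definite particle number. If $\lambda\kappa\le c$, Lemma 5.1 gives $\langle\mathcal N\rangle_{\Psi'}<1$, so $\Psi'$ has exactly $n$ particles.

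Lemma 5.3 gives $\|\gamma_{\Psi'}-P\|_{\rm Tr}\le C\log N$, and hence $|X(\Psi')-y|^2\le C\eta$. Finally,
$$
\mathcal F(\Psi')-F(h)\le F(h')-F(h)\le L\langle\mathcal N\rangle_{\Psi_*}\le C\eta .
$$
The claim follows from (3.4). ∎

*Proof of Theorem 3(a).* By (4.2),
$$
(\mathcal H-E-\sigma e_j)A_\sigma(u_j)\Psi=\sigma R_\sigma(u_j)\Psi .
$$
By (6.1), we can choose $\omega=C\eta\ge\omega_0$ with $\Psi\in{\rm Ran}\,\Pi_\omega$. Then $K+\omega\le C(\mathcal H-E+\eta)$. The left side of (2.2) is therefore at most
$$
C\sum_\sigma\|(K+\omega)^{-1/2}R_\sigma(u_j)\Psi\|^2\le C\delta ,
$$
by Proposition 4.1(c). ∎

## 7. Proof of Theorems 2, 3(b) and 4

We use the Hardy–Littlewood maximal inequality in the following form. If $m$ is a finite positive measure on $\mathbb R$, then $m([x-s,x+s])\le Bs$ for all $s\ge0$, except for $x$ in a set of Lebesgue measure at most $Cm(\mathbb R)/B$.

### 7.1. Averaging over the chemical potential

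Define
$$
G_0(z,\mu)=-{\rm Tr}\,h(z,\mu)_-,\qquad
G_1(z,\mu)=\inf_\psi\Big\{\langle d\Gamma(h(z,\mu))\rangle_\psi+\tfrac12\sum_\alpha\big(\langle X_\alpha^2\rangle_\psi-\langle X_\alpha\rangle_\psi^2\big)\Big\}.
$$
Thus $G_1=G_0+F$. Both functions are finite infima of continuous affine functions of $(z,\mu)$. They are concave and nonincreasing in $\mu$, and $G_0\le G_1\le0$.

For $G\in\{G_0,G_1\}$ and $t\in\ell^2$, set
$$
\mathcal G(t,\mu)=\max_z\big\{G(z,\mu)-\tfrac12|z-t|^2\big\}.
$$
We use the standard properties of this Moreau envelope. The maximizer $z=z(t,\mu)$ is unique, and it is characterized by $z-t$ being a supergradient of $G(\cdot,\mu)$ at $z$. The function $\mathcal G$ is jointly concave, and $\nabla_t\mathcal G=z-t$ is $1$-Lipschitz in $t$.

**Lemma 7.1.** *Let $|t|\le C\delta^{-1/2}$. Then $h(z(t,\mu),\mu)$ is admissible. If $\lambda\kappa\le c$, it is $(\kappa,0)$-regular for all $\mu\in I$ outside a set of measure at most $C/\kappa$.*

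*Proof.* For $\mu\in I+[-3,3]$ we have $-CN\le G(t,\mu)\le\mathcal G(t,\mu)\le0$. Hence $|z-t|^2\le CN$, which gives admissibility by (3.1).

By concavity, $n(\mu)=-\partial_\mu^+\mathcal G$ is nondecreasing, and $0\le n\le CN$ on $I'=I+[-2,2]$. Write $z(\mu)=z(t,\mu)$. The function
$$
(z',\mu')\mapsto G(z',\mu')-\tfrac12|z'-t|^2+n(\mu)\mu'
$$
is maximal at $(z(\mu),\mu)$. It remains concave, and maximal there, after adding $\frac12|z'-z(\mu)|^2$. Evaluating at $(z(\mu'),\mu')$ gives
$$
\tfrac12|z(\mu')-z(\mu)|^2\le\mathcal G(t,\mu)-\mathcal G(t,\mu')-n(\mu)(\mu'-\mu)\le(\mu'-\mu)\big(n(\mu')-n(\mu)\big).
$$

Outside a set of $\mu$ of measure $C/\kappa$, the maximal inequality gives $|n(\mu')-n(\mu)|\le\kappa N|\mu'-\mu|$ for all $\mu'\in I'$. For such $\mu$, (3.1) implies
$$
\|(z(\mu')-z(\mu))\cdot f\|_\infty\le C\sqrt{\lambda\kappa}\,|\mu'-\mu|\le\tfrac12|\mu'-\mu| .\tag{7.1}
$$

Let $e_j(\mu')$ be the ordered eigenvalues of $h(z(\mu'),\mu')$. Put $\mu_j=\inf\{\mu'\in I':e_j(\mu')\le0\}$ when this set is nonempty. There are at most $CN$ such indices.

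Suppose that $\mu$ satisfies (7.1) and $|e_j(\mu)|\le\Omega\le1$. By min-max, $e_j(\mu+2\Omega)\le0$, while $e_j(\mu')>0$ for $\mu'<\mu-2\Omega$. Thus $|\mu_j-\mu|\le2\Omega$. A second application of the maximal inequality, to the counting measure of the $\mu_j$, finishes the proof. ∎

*Proof of Theorem 2.* The vector $y^{\rm H}$ is a supergradient of $G_0(\cdot,\mu)$ at $y^{\rm H}$. Hence $y^{\rm H}=z(0,\mu)$ for $G=G_0$. Apply Lemma 7.1 with $\kappa$ a large multiple of $1/\varepsilon$, and take $\lambda_0=c/\kappa$. For regular $\mu$ the operator $h^{\rm H}$ has no kernel, so $\gamma^{\rm H}=P$ and Theorem 1 applies. ∎

### 7.2. Averaging over the trap

*Proof of Theorem 3(b).* Consider first any trap within bounded distance of $U$. By (3.2),
$$
\mathcal H=\mathscr E(\gamma^{\rm H})+\mathbb H_0+\tfrac12\sum_\alpha(X_\alpha-y_\alpha^{\rm H})^2,
$$
where $\mathbb H_0$ refers to $h^{\rm H}$. The quasi-free state with density matrix $\gamma^{\rm H}$ has variances at most ${\rm Tr}f_\alpha^2\gamma^{\rm H}$. Therefore $E\le\mathscr E(\gamma^{\rm H})+C$, and
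$$
\mathbb H_0+\tfrac12\sum_\alpha(X_\alpha-y^{\rm H}_\alpha)^2\le\mathcal H-E+C .
$$
It follows that a ground state $\Psi$ has mean particle number at most $CN$, and that $y=X(\Psi)$ satisfies $|y-y^{\rm H}|\le C$. Thus $h_\Psi$ is admissible. The operator $K=\mathcal H-E$, written as in (3.2) with this $y$, satisfies the first two bounds in (3.5). These imply the third bound for $\Omega\ge1$.

Now fix $\alpha$ and all the other random variables. Let $g(s)$ be the ground state energy when the $\alpha$-th term of $U_\xi-U$ is replaced by $s\varphi_\alpha$. This function is concave, with Lipschitz constant $CN$ on $[-3,3]$.

Apply the maximal inequality to $-g''$, and put $s_0=\tau\xi_\alpha/\alpha$. Except with probability $C/(B\tau\alpha^2)$, the function $g$ is differentiable at $s_0$ and
$$
g(s_0+s)\ge g(s_0)+sg'(s_0)-BN\alpha^3s^2\qquad(|s|\le1).
$$
Choose $B$ so that these probabilities sum to at most $\varepsilon$. Since $g'(s_0)=\delta^{-1/2}y_\alpha$, we obtain
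$$
K+s\,\delta^{-1/2}Y_\alpha\ge-BN\alpha^3s^2 .
$$
Taking $s=\pm\sqrt{\Omega/N}$ proves the third bound in (3.5) for $\Omega\le1$, with a constant depending on $B$.

Proposition 4.1 now applies, and $K\Psi=0$. We conclude as in the proof of Theorem 3(a), with $\omega=C_0/N$. ∎

For Theorem 4 we need the exact identity $\mathcal H-E=K_y$. Write $U_\xi=U+t\cdot f$, where
$$
t_\alpha=\ell_\alpha\xi_\alpha,\qquad\ell_\alpha=\frac\tau{\alpha\sqrt\delta}.
$$
Take $G=G_1$, suppress $\mu$, and let $(\mathbf b_\alpha)$ be the standard basis of $\ell^2$.

**Lemma 7.2.** *Let $\mu\in I$ and $\hbar\le\hbar_0(\tau)$. The probability that $G$ has more than one supergradient at $z(t)$ is at most $C\lambda$.*

*Proof.* Put $y(t)=z(t)-t=\nabla\mathcal G(t)$. Since $y$ is Lipschitz, all the derivatives $S_\alpha=-\partial_\alpha^2\mathcal G(t)\ge0$ exist almost surely.

*Step 1: non-uniqueness forces $\sum_\alpha S_\alpha\ge1$.* Define
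$$
D(w)=\limsup_{s\downarrow0}\,2s^{-2}\big(\mathcal G(t)+s\,y(t)\cdot w-\mathcal G(t+sw)\big).
$$
For finitely supported $w$, write $w$ as the convex combination of the vectors $(w_\alpha/p_\alpha)\mathbf b_\alpha$ with weights $p_\alpha=w_\alpha^2/|w|^2$. Concavity gives $D(w)\le|w|^2\sum_\alpha S_\alpha$. Since $y$ is Lipschitz, $D$ is continuous, so the inequality holds for every $w$.

Suppose $y_1\ne y(t)$ is another supergradient, and put $w=y(t)-y_1$. For $0\le s\le1$, the vector $y(t)-sw$ is also a supergradient at $z(t)$. Hence $z(t+sw)=z(t)$, and $D(w)=|w|^2$. This proves the claim.

It remains to show that $\sum_\alpha\mathbb ES_\alpha\le C\lambda$. Let $g(s)$ denote $\mathcal G$ as a function of $t_\alpha=s$, with the other coordinates fixed. Then
$$
\mathbb ES_\alpha=\frac1{2\ell_\alpha}\,\mathbb E\big[g'(-\ell_\alpha)-g'(\ell_\alpha)\big].\tag{7.2}
$$

*Step 2: large $\alpha$.* Let $\psi$ be an $n$-particle minimizer of $\mathcal F$ for an admissible $h(z,\mu)$. By (3.3) and Lemma 3.2, $n\le CN$. Put $K=K_{X(\psi)}$. Its restrictions to consecutive sectors satisfy
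$$
K^{(n)}=K^{(n-1)}+h_{x_1}+W,\qquad K^{(n-1)}\ge0 .
$$
Here $W$ is a multiplication operator with $|W|\le C$, by (3.1).

Test $K\psi=0$ against $\chi(x_1)^2\psi$, where $\chi=e^{\min(|x|,R)/2}$. This gives $\langle\chi\psi,(U(x_1)-C)\chi\psi\rangle\le0$, and hence $\|\chi\psi\|\le C$ uniformly in $R$. By Lemma 3.1,
$$
|\langle X_\alpha\rangle_\psi|\le C\sqrt\delta\,N\alpha^{-5}.
$$

The vector $X(\psi)$ is a supergradient of $G$ at $z$. By concavity, $y_\alpha(t)$ lies between the values of $\langle X_\alpha\rangle_\psi$ for minimizers at $z(t)\pm s\mathbf b_\alpha$, with $s>0$ small. It therefore obeys the same bound. By (7.2),
$$
\mathbb ES_\alpha\le C\lambda\tau^{-1}\alpha^{-4}.\tag{7.3}
$$

*Step 3: small $\alpha$.* Let $z$ be the maximizer at $t_\alpha=0$, and write $\ell=\ell_\alpha$. By concavity and the definition of $\mathcal G$,
$$
\ell\big(g'(-\ell)-g'(\ell)\big)\le2g(0)-g(2\ell)-g(-2\ell)\le2G(z)-G(z+2\ell\mathbf b_\alpha)-G(z-2\ell\mathbf b_\alpha).
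$$
By (3.3) and Weyl's law,
$$
G(z)=-c_dN\int(U+z\cdot f-\mu)_-^{1+d/2}\,dx+o(N).
$$
The remainder is uniform for $|z|\le C\delta^{-1/2}$. Indeed, these potentials $z\cdot f$ are bounded in $W^{1,\infty}$ by Lemma 3.1, so Dirichlet–Neumann bracketing applies uniformly.

For $d\ge2$, the function $x\mapsto x_-^{1+d/2}$ is locally $C^{1,1}$. Also, the integrands are supported in a fixed ball, on which $|2\ell f_\alpha|\le C\tau\alpha^{-6}$. Thus the second difference above is at most $CN\tau^2\alpha^{-12}+o(N)$, and
$$
\mathbb ES_\alpha\le\lambda\big(C\alpha^{-10}+\alpha^2\tau^{-2}o(1)\big).\tag{7.4}
$$
Use (7.4) for $\alpha\le1/\tau$ and (7.3) for $\alpha>1/\tau$. For $\hbar\le\hbar_0(\tau)$, the sum is at most $C\lambda$. ∎

### 7.3. Proof of Theorem 4

Choose $\kappa$ to be a large multiple of $1/\varepsilon$, and let $\vartheta=\lambda\kappa$ be sufficiently small in terms of $\varepsilon$. By Lemmas 7.1 and 7.2, two events hold together with probability at least $1-\varepsilon$. The operator $h=h(z,\mu)$, with $z=z(t,\mu)$, is $(\kappa,0)$-regular, and $y=z-t$ is the only supergradient of $G_1$ at $z$. We work on this event.

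*The ground state.* Every minimizer of $\mathcal F$ then has $X(\psi)=y$, so $K=K_y$ has lowest eigenvalue zero. By (3.2) for the trap $U+t\cdot f$, we have $\mathcal H-E=K$. By (3.4), every ground state satisfies $X(\Psi)=y$, that is, $h=h_\Psi$.

Lemma 5.1 gives
$$
1-|\langle\Phi,\Psi\rangle|^2\le\langle\mathcal N\rangle_\Psi\le C\vartheta<1 .
$$
No ground state is orthogonal to $\Phi$, so the ground state is unique. This proves (i). In particular, $\Psi$ has definite particle number.

*Lower bounds.* Let $k\ge1$ and $L=E_k^0\le1$. In Lemma 5.2 we have $\mathbb D\ge\min((1-\epsilon)\mathbb H_0,L)$. Taking $\epsilon=\sqrt\vartheta$ and using min-max, we obtain
$$
E_k\ge(1-C\sqrt\vartheta)E_k^0 .\tag{7.5}
$$
Regularity gives $E_1^0\ge1/(\kappa N)$. Applying the same argument with $L=1/(\kappa N)$ yields $E_1\ge c_\varepsilon/N$.

*Upper bounds.* Let $L=E_{k'}^0\le1$, $p=\mathbb 1(|h|\le L)$ and $q=1-p$. The first $k'+1$ eigenvectors of $\mathbb H_0$ can be labelled by sets $J$ of excited modes in ${\rm Ran}\,p$, with energies $E_J^0=\sum_{j\in J}|e_j|\le L$. Regularity implies that the $i$-th smallest $|e_j|$ is at least $i/(\kappa N)$, as long as it is at most $1$. Hence
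$$
\nu(L)+|J|^2\le3\kappa NL .\tag{7.6}
$$

Factor Fock space according to $p\oplus q$. Let $\rho_J$ be the product of the occupation state $J$ on the first factor and the reduced state of $\Psi$ on the second. We claim that
$$
{\rm Tr}\,K\rho_J\le E_J^0+C\delta\big(\nu(L)+|J|^2\big).\tag{7.7}
$$

To prove this, put
$$
g_\alpha=f_\alpha-qf_\alpha q,\qquad Z_\alpha=d\Gamma(g_\alpha)-{\rm Tr}\,g_\alpha P,\qquad Y_\alpha'=Y_\alpha-Z_\alpha .
$$
The operator $Y_\alpha'$ acts only on the second factor, and $\langle Y_\alpha'\rangle_\Psi=-\langle Z_\alpha\rangle_\Psi$. Let
$$
\bar Z_\alpha={\rm Tr}\,Z_\alpha\rho_J=\sum_{j\in J}{\rm sgn}(e_j)\langle u_j,f_\alpha u_j\rangle .
$$
Terms that change the particle number in the first factor have zero expectation in $\rho_J$. Therefore ${\rm Tr}\,Y_\alpha'Z_\alpha\rho_J=-\langle Z_\alpha\rangle_\Psi\bar Z_\alpha$. Subtracting $\langle K\rangle_\Psi=0$, and using $Y_\alpha'^2-Y_\alpha^2=Z_\alpha^2-\{Y_\alpha,Z_\alpha\}$, we find
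$$
{\rm Tr}\,K\rho_J\le E_J^0+\sum_\alpha\Big(\|Z_\alpha\Psi\|^2+\bar Z_\alpha^2+{\rm Tr}\,Z_\alpha^2\rho_J+|\langle\{Y_\alpha,Z_\alpha\}\rangle_\Psi|\Big).
$$

The operator $Z_\alpha$ is quadratic and normal ordered in the $c_j$. The standard Hilbert–Schmidt bound for such operators [BPS, Lemma 3.1] gives
$$
\|Z_\alpha\Psi\|^2\le C\|g_\alpha\|_{\rm HS}^2\langle\mathcal N+1\rangle_\Psi\le C\|f_\alpha p\|_{\rm HS}^2 .
$$
Since the occupations in the first factor are definite, the anticommutation relations give
$$
{\rm Tr}\,Z_\alpha^2\rho_J\le\bar Z_\alpha^2+\|pf_\alpha p\|_{\rm HS}^2+\|qf_\alpha p\|_{\rm HS}^2 .
$$
By (3.1), $\sum_\alpha\|f_\alpha p\|_{\rm HS}^2\le C\delta\nu(L)$ and $\sum_\alpha\bar Z_\alpha^2\le C\delta|J|^2$. This controls the first three terms.

For the last term, put $v_{j\alpha}=(1-p/2)f_\alpha u_j$ and $\sigma_j=-{\rm sgn}(e_j)$. Then
$$
Z_\alpha=\sum_{|e_j|\le L}{\rm sgn}(e_j)\,c_j^*A_{\sigma_j}(v_{j\alpha})+{\rm h.c.},\qquad\|v_{j\alpha}\|\le C\sqrt\delta\,\alpha^{-5}.
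$$
For each summand, write $\{Y_\alpha,c_j^*A\}=c_j^*\{Y_\alpha,A\}+[Y_\alpha,c_j^*]A$. The second term has norm at most $C\delta\alpha^{-5}$. By Proposition 4.1(a) and (b), the expectation of the first is at most
$$
\|(K+\omega_0)^{1/2}c_j\Psi\|\,\|(K+\omega_0)^{-1/2}\{Y_\alpha,A\}\Psi\|\le C\delta\alpha^{-2}.
$$
Summing over $\alpha$ and $j$ proves (7.7).

The states $\rho_J$ have orthogonal supports, so their sum is at most $1$ and has trace $k'+1$. Ky Fan's variational principle, (7.6) and (7.7) give
$$
\sum_{i=0}^{k'}E_i\le\sum_{i=0}^{k'}E_i^0+C\vartheta(k'+1)L .
$$
Subtracting the bounds (7.5) for $i<k$, we obtain
$$
(k'-k+1)E_k\le(k'-k+1)L+C\sqrt\vartheta\,(k'+1)L .
$$
Finally, $(k'+1)/(k'-k+1)\le1+1/\varepsilon$. Thus $E_k\le(1+\varepsilon)E^0_{k'}$ for $\vartheta$ small enough. Together with (7.5), this proves (ii). ∎
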